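# Signed polygons and the monotonicity of random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Gao, Isaev and McKay that uniformly random regular graphs can be coupled monotonically in the degree. One coupling works for all degrees at once. The main step shows that the likelihood ratio for planting a perfect matching in a random regular graph is, up to a smaller error, a function of the signed triangle count. We also obtain central limit theorems for perfect matchings and for triangles in new ranges of the degree.

## 1. Introduction

Let $G(n,d)$ be a uniformly random $d$-regular graph on $[n]$. Call $d\in\{0,\dots,n-1\}$ *admissible* if $dn$ is even. Gao, Isaev and McKay [GIM, Conjecture 1.2] conjectured the following.

> If $d_1\le d_2$ are admissible and $(d_1,d_2)\notin\{(1,2),(n-3,n-2)\}$, then there is a coupling in which $G(n,d_1)\subseteq G(n,d_2)$ with probability $1-o(1)$.

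Up to complementation, the known cases are these (see [HLMPW] for a summary):

- $d_1=1$.
- $\min(d_1,d_2-d_1)\gg n/\log n$ (Isaev, McKay, Southwell and Zhukovskii [IMSZ]).
- $d_1\gg\log n$ and $d_2-d_1=\Omega(d_1)$, from the proof of the Kim–Vu sandwich conjecture by Behague, Il'kovič and Montgomery [BIM].
- $d_2=d_1+1$ and $1\ll d_1\ll n^{1/3}$ (Gao [G1]).
- $n$ even, $3\le d_1\le n^{1/7}/\log n$ and $d_2\to\infty$ (Hollom, Lichev, Mond, Portier and Wang [HLMPW], extending [G1]).

We prove the whole conjecture, in a stronger form.

**Theorem 1.** There is a coupling of graphs $G_d\sim G(n,d)$, over all admissible $d$, with the following property. With probability $1-o(1)$, we have $G_{d_1}\subseteq G_{d_2}$ simultaneously for all admissible $d_1\le d_2$ with $(d_1,d_2)\notin\{(1,2),(n-3,n-2)\}$.

The proof has two further consequences.

**Theorem 2.** Fix $\delta>0$. Let $n^\delta\le d\le(1-\delta)n$ be admissible and put $p=d/(n-1)$.

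(a) The number $T_3$ of triangles in $G(n,d)$ satisfies
$$\frac{T_3-\mathbb ET_3}{\sqrt{\binom n3p^3(1-p)^3}}\Rightarrow\mathcal N(0,1).$$

(b) For even $n$, the number $Y$ of perfect matchings in $G(n,d)$ satisfies
$$\sqrt{\frac{6d^3}{(1-p)^3}}\left(\frac{Y}{\mathbb EY}-1\right)\Rightarrow\mathcal N(0,1).$$

Normality of $T_3$ was known for $1\ll d=O(\sqrt n)$ (Gao [G2]) and for $\min(d,n-d)\ge n/\log n$ (Sah and Sawhney [SS]). Part (a) closes the gap between these ranges.

Normality of $Y$ was known for $1\ll d=O(n^{1/7}/\log n)$. Gao [G1] proved this and conjectured it whenever $\min(d,n-d)\to\infty$, and Sah and Sawhney asked about the dense case. Part (b) extends normality to all $d\le(1-\delta)n$. It uses an explicit scale, and we do not estimate $\operatorname{Var}Y$.

**Corollary 3.** Let $n$ be even and $d\to\infty$. The union of independent copies of $G(n,d-1)$ and $G(n,1)$, conditioned to be edge-disjoint, is at total variation distance $o(1)$ from $G(n,d)$.

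This is the perfect-matching case of the sprinkling conjecture of [IMSZ]. It was known for $d=o(n^{1/3})$ and in a range of nearly linear degrees. We do not prove the other cases of that conjecture.

### The idea

Jin, Ke and Luo [JKL] test for communities by subtracting from the adjacency matrix the rank-one matrix determined by the degrees, and summing products around nondegenerate polygons. Their statistics extend the signed triangles of [BDER]. Their lower bounds use matrix scaling to match the degrees of the two models. Our setting resembles theirs in that, once degrees are matched, the remaining signal lies in signed polygons, which have small variance.

We compare two laws with identical degrees: $G(n,d)$, and $G(n,d)$ with a planted perfect matching. Section 3 expands the logarithm of their likelihood ratio in signed subgraph counts. Section 4 bounds these counts under both laws. The resulting total variation bounds are summable in $d$, so we can add one matching at a time. Section 6 treats small $d$.

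Signed subgraph counts are Janson's graph factors [J1]. Their reduction to graphs without leaves (Lemma 10) is a quantitative version of an argument in [SS].

## 2. Reduction to one step

Call the vertex $w=n$ the *root*. Let $\Omega_k$ be the set of graphs on $[n]$ with degree sequence $(k,\dots,k)$ if $kn$ is even, and $(k,\dots,k,k-1)$ if $kn$ is odd. Let $\mu_k$ be the uniform law on $\Omega_k$.

The degree sequences of $\Omega_d$ and $\Omega_{d-1}$ differ by $h=(1,\dots,1,r)$. Here $r=1$ for even $n$, and $r\in\{0,2\}$ for odd $n$. A *layer* is a simple graph with degree sequence $h$, and $Y(G)$ is the number of layers contained in $G$. For even $n$, layers are perfect matchings.

Let $\pi_d$ be uniform on the pairs $G^-\subseteq G^+$ in $\Omega_{d-1}\times\Omega_d$. The estimates below show that such pairs exist. Writing $\overline G$ for the complement of $G$, the marginals of $\pi_d$ are
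$$\nu_d^+(G)\propto Y(G)\quad(G\in\Omega_d),\qquad \nu_d^-(G)\propto Y(\overline G)\quad(G\in\Omega_{d-1}).$$

Let $\rho(n,d)$ be the minimum of $\mathbb P(G^-\not\subseteq G^+)$ over all couplings of $\mu_{d-1}$ and $\mu_d$. If some law on nested pairs has marginals within total variation distances $a$ and $b$ of uniform, then $\rho(n,d)\le a+b$.

**Proposition 4.**

(i) Uniformly for $3\le d\le 2n/3$,
$$d_{TV}(\nu_d^+,\mu_d)+d_{TV}(\nu_d^-,\mu_{d-1})=O(d^{-5/4}).$$

(ii) For every fixed $d\ge3$, $\rho(n,d)\to0$.

*Proof of Theorem 1.* By Proposition 4 and dominated convergence, $\sum_{3\le d\le2n/3}\rho(n,d)\to0$. This gives couplings of consecutive admissible degrees in $[2,2n/3]$ with total failure probability $o(1)$. When $n$ is odd, each coupling is composed of two steps.

Complementation gives the remaining consecutive pairs in $[2,n-3]$. Glue these couplings into a Markov chain. This proves the theorem for odd $n$, since degrees $0$ and $n-1$ are trivial.

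For even $n$, the graph $G_3$ contains the perfect matching $G_3\setminus G_2$ with probability $1-o(1)$. Let $G_1$ be a uniform perfect matching of $G_3$, or of $K_n$ if $G_3$ has none. Its law is invariant under relabelling, so it is $G(n,1)$. Construct $G_{n-2}$ from $G_{n-4}$ in the complementary way. ∎

## 3. A signed subgraph expansion of the hafnian

Let $N$ be even, and let $J$ be the all-ones matrix. For a symmetric $N\times N$ matrix $P$, the hafnian $\operatorname{haf}P$ is the sum of $\prod_{e\in M}P_e$ over perfect matchings $M$ of $[N]$. It does not depend on the diagonal.

For a multigraph $H$, with loops allowed and counted twice in degrees, let $c(H)$ be its number of components and put
$$\hom(H,P)=\sum_{\phi:V(H)\to[N]}\ \prod_{ab\in E(H)}P_{\phi(a)\phi(b)}.$$

**Theorem 5.** Fix $0<\gamma<1/3$ and put $\varepsilon=N^{-\gamma}$. There are a finite family $\mathcal H=\mathcal H(\gamma)$ of multigraphs of minimum degree at least 2, and coefficients $b_H=b_H(N,\gamma)=O(1)$, with the following property. If $P$ is symmetric and doubly stochastic, has entries in $[0,\varepsilon]$, and satisfies $\|P-J/N\|_{\rm op}\le\varepsilon$, then
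$$\log\frac{\operatorname{haf}P}{\operatorname{haf}(J/N)}=\sum_{H\in\mathcal H}b_H\,N^{1-c(H)}\hom(H,P-J/N)+O(N^{-2}).\tag{1}$$
The coefficient of the triangle is $-1/6+o(1)$.

McCullagh [Mc] obtained a related formula for permanents with entries of order $1/N$. Our proof moves an unmatched vertex along alternating paths, as in the Markov chain studied in [JS].

*Proof.* In Steps 1–3, assume that all entries of $P$ are positive. For a set $S$ of even size put
$$z(S)=\operatorname{haf}P[[N]\setminus S]\,/\operatorname{haf}P .$$
All sets $S$ have bounded size, and implied constants may depend on that size. We write $S+u$ for $S\cup\{u\}$. Expanding at a vertex $v\notin S$ gives
$$z(S)=\sum_{u\notin S+v}P_{vu}\,z(S+v+u).\tag{2}$$

**Step 1: a reversal identity.** Let $|S|$ be odd, and let $u,u'\notin S$ be distinct. Choose a perfect matching $M$ of $[N]\setminus(S+u)$ with probability proportional to $\prod_{e\in M}P_e$. View $M$ as a permutation matrix that fixes the points of $S+u$.

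Put $\ell_0=\lceil10/\gamma\rceil$ and $\ell=3\ell_0$. Consider a product of copies of $P$ and $M$.

- If it contains a factor $P$, its entries are at most $\varepsilon$.
- If it contains at least $\ell_0$ factors $P$, call it *long*. Its entries are then $1/N+O(N^{-10})$.

The second statement holds because $XZ-J/N=(X-J/N)(Z-J/N)$ for doubly stochastic $X$ and $Z$.

Expand $z(S+u)\,\mathbb E(PM)^\ell_{uu'}$ over walks $x_0=u,x_1,\dots,x_{2\ell}=u'$. The weight of a walk is
$$z(S+u)\prod_{i<\ell}P_{x_{2i}x_{2i+1}}\cdot\mathbb P\big(M(x_{2i+1})=x_{2i+2}\text{ for all }i<\ell\big).\tag{3}$$
Call a walk *proper* if its vertices are distinct and avoid $S$. Its weight is then
$$z(S\cup\{x_0,\dots,x_{2\ell}\})\prod_{i<2\ell}P_{x_ix_{i+1}},$$
which is unchanged when the walk is reversed.

Let $D(u,u')$ be the total weight of the improper walks. Subtract the expansion with $u$ and $u'$ exchanged. The proper walks cancel, leaving
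$$z(S+u)-z(S+u')=N\big[D(u,u')-D(u',u)\big]+O(N^{-9})\big(z(S+u)+z(S+u')\big).\tag{4}$$

**Step 2: improper walks are rare.** We claim that
$$0\le D(u,u')=O(\varepsilon/N)\,z(S+u).\tag{5}$$
Fix $M$, and consider an improper walk of nonzero weight in $(PM)^\ell_{uu'}$. Let $k$ be the first time that $x_k\in S\cup\{x_0,\dots,x_{k-1}\}$. This cannot happen at an $M$-step, because $M$ fixes $S+u$ and pairs the earlier interior vertices with each other. So $k$ is odd. There are two cases.

*Case $x_k=v\in S$.* Cutting at time $k$ bounds the total weight by $X_{uv}Z_{vu'}$, where one of $X,Z$ is long. The product $X$ contains a factor $P$. So does $Z$, unless $Z=M$, in which case $Z_{vu'}=0$. The bound is therefore $O(\varepsilon/N)$.

*Case $x_k=x_i$ with $i<k$.* Cutting at both times gives the bound $\sum_vX_{uv}R_{vv}Z_{vu'}$. Here $R$ contains a factor $P$, and one of $X,R,Z$ is long. If $X$ or $Z$ is long, the sum is at most $2\varepsilon/N$. If $R$ is long, the sum is at most $(2/N)(XZ)_{uu'}$. Either $XZ$ contains a factor $P$, or $XZ=M$ and this entry is zero.

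Summing over the boundedly many choices of $i,k,v$ proves (5).

By (4) and (5), $z(S+u)=(1+O(\varepsilon))z(S+u')$. Using (2) and inducting from $z(\emptyset)=1$, we obtain
$$z(S)=1+O(\varepsilon)\qquad\text{for all bounded even }S.\tag{6}$$

**Step 3: iteration.** Let $H$ be a multigraph with $k$ labelled vertices, and let $c_0(H)$ be the number of its components that contain no label. For $\mathbf u\in[N]^k$, let $t_H(\mathbf u)$ be $N^{-c_0(H)}$ times the sum defining $\hom(H,P)$, restricted to maps sending the labels to $\mathbf u$.

A *local polynomial* is a linear combination of the $t_H$, over $H$ of bounded size, with $O(1)$ coefficients that do not depend on $P$ or $\mathbf u$. Products of local polynomials are local.

Locality is also preserved by the following operation. Start with a local polynomial in $(\mathbf u,\mathbf v)$. Multiply it by $\prod_{e\in F}P_e$, where $F$ is a multigraph on the labels in which every label in $\mathbf v$ is connected to a label in $\mathbf u$. Then sum over all $\mathbf v$ whose entries are distinct from one another and from those of $\mathbf u$. Indeed, the unrestricted sum creates no new unlabelled component. The restrictions are removed by inclusion–exclusion, which only identifies vertices.

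We prove the following by induction on $j\le j_*:=\lceil3/\gamma\rceil$.

> For each fixed even $k$ there is a local polynomial $Q$ such that $z(S)=Q(S)+O(\varepsilon^j)$ for all ordered sets $S$ of size $k$.

The case $j=1$ is (6). Assume the statement for some $j<j_*$ and all $k$.

For odd $S$, let $\bar z(S)$ be the average of $z(S+u')$ over $u'\notin S$. Averaging (4) gives
$$z(S+u)-\bar z(S)=\frac N{N-|S|}\sum_{u'\notin S+u}\big[D(u,u')-D(u',u)\big]+O(N^{-9}).\tag{7}$$

Group the walks in (7) by the pattern of equalities among their vertices and the elements of $S$. For each pattern, the weight (3) is either always zero or has the form $z(T)\prod_{e\in F}P_e$. The multigraph $F$ consists of the $P$-steps and the distinct non-loop $M$-edges. It is connected and contains $u$. The set $T$ consists of $S$, the starting vertex, and the ends of these $M$-edges.

By (5) and (6), the nonnegative coefficients $\prod_{e\in F}P_e$ in (7) have total sum $O(\varepsilon)$. Substituting the induction hypothesis for each $z(T)$ therefore gives
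$$z(S+u)-\bar z(S)=\text{a local polynomial in }(S,u)+O(\varepsilon^{j+1}).\tag{8}$$

Now let $|S|$ be even and put $S'=S+v$. Since $P$ is stochastic, (2) gives
$$z(S'+u)-z(S)=\sum_{u'\notin S'}P_{vu'}\big[z(S'+u)-z(S'+u')\big]+z(S'+u)\sum_{x\in S'}P_{vx}.$$
Apply (8) to the first term. Apply the induction hypothesis to the second, whose coefficient is $O(\varepsilon)$. The right side becomes a local polynomial plus $O(\varepsilon^{j+1})$. Induction on $|S|$ completes the step.

**Step 4: interpolation.** Drop the positivity assumption and put $U=P-J/N$. For $0\le t<1$, the matrix $P_t=J/N+tU$ is positive and satisfies the hypotheses. With $z_t$ defined from $P_t$,
$$\frac d{dt}\log\operatorname{haf}P_t=\frac12\sum_{u\ne v}U_{uv}\,z_t(\{u,v\}).$$
Insert Step 3 with $j=j_*$. Since $\sum|U_{uv}|\le2N$, the error is $O(N^{-2})$.

Expand each factor $P_t$ as $1/N+tU$. Choosing $1/N$ deletes an edge and creates at most one unlabelled component, so we obtain a local polynomial in $U$. Multiplying by $U_{uv}$ and summing over $u\neq v$ gives terms $O(1)\,N^{1-c(H)}\hom(H,U)$.

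Isolated vertices can be removed without changing these terms. Terms with a vertex of degree one vanish, because $U\mathbf 1=0$. Integrating over $t$, and using continuity at $t=1$, proves (1). In particular $\operatorname{haf}P>0$.

**Step 5: the triangle coefficient.** Test (1) on the two-community matrix $P=(J+\theta\sigma\sigma^{\mathsf T})/N$, where $\sigma\in\{\pm1\}^N$ has sum zero and $0\le\theta\le\varepsilon$. The cycle $C_k$ contributes $b_{C_k}\theta^k$. Every other $H$ contributes $O(N^{1-c(H)+v(H)-e(H)})=O(1/N)$.

The elementary symmetric polynomial of degree $2k$ in $\sigma$ equals $(-1)^k\binom{N/2}k$. Hence
$$\frac{\operatorname{haf}P}{\operatorname{haf}(J/N)}=\sum_k(-\theta)^k\binom{N/2}k\frac{(2k-1)!!\,(N-2k-1)!!}{(N-1)!!}=\sum_k(-\theta)^k\frac{\binom{N/2}k^2}{\binom N{2k}}.$$
The last fraction is at most 1, and equals $4^{-k}\binom{2k}k+O(1/N)$ for fixed $k$. So the sum is $(1+\theta)^{-1/2}+O(\varepsilon^4+1/N)$.

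Take logarithms and compare the two expressions at $\theta=\varepsilon/3,\,2\varepsilon/3,\,\varepsilon$. This gives $b_{C_3}=-1/6+O(\varepsilon+N^{-1}\varepsilon^{-3})$. ∎

## 4. Signed counts in graphs with given degrees

In Sections 4 and 5, fix $\delta>0$ and assume $n^\delta\le d\le(1-\delta)n$. Put
$$p=\frac d{n-1},\qquad\eta=\frac{\log n}{\sqrt d},\qquad B=A-p(J-I),$$
where $A$ is the adjacency matrix of the graph under consideration. A quantity is *negligible* if it is $O(n^{-C})$ for every $C$.

### 4.1. Products of centred edges

In this subsection, $X$ is a graph of maximum degree at most 2. The graph $G$ is uniform among the graphs that share no edge with $X$ and have given degrees $g_v\in[d-2,d+2]$. Pairs outside $X$ are called *allowed*.

**Lemma 6.** Let $R$ be a bounded set of vertices and let $I\subseteq R$. Except with negligible probability, the number of vertices outside $R$ whose neighbourhood in $R$ is exactly $I$ is
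$$np^{|I|}(1-p)^{|R\setminus I|}+O(\sqrt d\log n).$$

*Proof.* We use induction on $|R|$. Write $R=R'+u$, and let $T$ be the set of vertices outside $R'$ with a given neighbourhood in $R'$. It suffices to show that $\deg_T(u)=p|T|+O(\sqrt d\log n)$.

Take $v\notin R$. Consider the vertices outside $R+v$ that are adjacent in $G$ to exactly one of $u,v$, and in $X$ to neither. Condition on this set and on all edges except those joining it to $\{u,v\}$. This determines $T$.

The set has size $O(d)$. It is split uniformly between $u$ and $v$ into parts of prescribed sizes, which differ by $O(1)$. By Hoeffding's inequality for sampling without replacement, $\deg_T(u)-\deg_T(v)=O(\sqrt d\log n)$ except with negligible probability.

Now average over $v$, using $\sum_{v\in[n]}\deg_T(v)=(d+O(1))|T|$. ∎

We next describe the conditional law of $G[R]$ for a bounded set $R$. Call a vertex outside $R$ *free* if it has exactly one $G$-neighbour in $R$ and no $X$-neighbour in $R$. Let $\mathcal F$ record the set of free vertices and all edges of $G$, except those inside $R$ and those joining $R$ to free vertices.

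For $u\in R$, let $m_u$ be the number of neighbours of $u$ that are free or lie in $R$. Both $m_u$ and $j=e(G[R])$ are determined by $\mathcal F$. Put $m=np(1-p)^{|R|-1}$, so that $m\asymp d$. By Lemma 6, for a suitable constant $C$ the event
$$\mathcal E=\{|m_u/m-1|\le C\eta\text{ for all }u\in R\}$$
fails with negligible probability.

Let $x$ be a set of $j$ allowed pairs in $R$. The number of ways to attach the free vertices so that $G[R]=x$ is proportional to $1/\prod_u(m_u-\deg_xu)!$. Therefore, with $(a)_k$ the falling factorial,
$$\mathbb P(G[R]=x\mid\mathcal F)\ \propto\ \Psi(x):=\prod_{u\in R}\frac{(m_u)_{\deg_xu}}{m^{\deg_xu}}.\tag{9}$$
On $\mathcal E$ we have $\Psi(x)=1+O(\eta)$.

A first consequence is that, for every bounded set $F$ of allowed pairs,
$$\mathbb P(F\subseteq G)=O(p^{|F|}).\tag{10}$$
To see this, let $F'$ be any set of $|F|$ allowed pairs, and let $R$ contain the vertices of $F$ and $F'$. Then (9) gives $\mathbb P(F\subseteq G)\le2\,\mathbb P(F'\subseteq G)$, up to a negligible error. Averaging over $F'$ proves (10).

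To exploit cancellation, define $c_l(a)$ by
$$\sum_lc_l(a)\frac{y^l}{l!}=e^{-y}(1+y/m)^a.$$
Equivalently, $(a)_k/m^k=\sum_l\binom klc_l(a)$. On $\mathcal E$, the generating function with $a=m_u$ is $O(1)$ on the circle $|y|=1/\eta$. Cauchy's estimate gives $c_l(m_u)=O(\eta^l)$. Thus
$$\Psi(x)=\sum_{\mathbf l\in\mathbb Z_{\ge0}^R}\ \prod_{u\in R}c_{l_u}(m_u)\binom{\deg_xu}{l_u}.\tag{11}$$
The term indexed by $\mathbf l$ is a polynomial of degree at most $|\mathbf l|=\sum_u l_u$ in the edge indicators of $x$, with coefficients $O(\eta^{|\mathbf l|})$.

**Lemma 7.** For disjoint bounded sets $S,T$ of allowed pairs,
$$\mathbb E\Big[\prod_{e\in S}B_e\prod_{e\in T}A_e\Big]=O\big((p\eta)^{|S|}p^{|T|}\big).\tag{12}$$

*Proof.* First let $e_1,f_1,\dots,e_s,f_s$ be distinct allowed pairs outside $T$. Let $\psi$ be a function of boundedly many other edge indicators, with $|\psi|\le\prod_{e\in T}A_e$. We claim that
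$$\mathbb E\Big[\psi\prod_{i\le s}(A_{e_i}-A_{f_i})\Big]=O\big((p\eta)^sp^{|T|}\big).\tag{13}$$

Let $R$ contain all the vertices involved. Condition on $\mathcal F$ and on the indicators of all other pairs in $R$. The product is nonzero only when exactly one of $e_i,f_i$ is present for every $i$.

The signed sum of $\Psi$ over these $2^s$ configurations is a mixed difference of order $s$. It annihilates the terms of (11) with $|\mathbf l|<s$, so it is $O(\eta^s)$ on $\mathcal E$. The unsigned sum is $2^s+O(\eta)$. Up to a negligible error, the left side of (13) is therefore
$$O(\eta^s)\,\mathbb E\Big[|\psi|\prod_i|A_{e_i}-A_{f_i}|\Big].$$
Now (13) follows from (10).

Next write $S=\{e_1,\dots,e_s\}$, and let $f_1,\dots,f_s$ be independent uniform allowed pairs. The average of $A_f$ over allowed pairs is a deterministic number $p_0=p+O(1/n)$. Hence
$$\prod_i(A_{e_i}-p_0)=\mathbb E_f\prod_i(A_{e_i}-A_{f_i}).\tag{14}$$

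Call $i$ a *repeat* if $f_i\in S\cup T\cup\{f_1,\dots,f_{i-1}\}$. The probability of $b$ repeats is $O(n^{-2b})$. With $b$ repeats, at most $2b$ factors involve a repeated pair. Absorb these factors into $\psi$. By (13), such choices contribute
$$O\big((p\eta)^sp^{|T|}(np\eta)^{-2b}\big)=O\big((p\eta)^sp^{|T|}d^{-b}\big).\tag{15}$$
This proves (12) with centring $p_0$. Since $p-p_0=O(p\eta)$, expanding the product gives (12) as stated. ∎

### 4.2. Signed counts under the uniform and planted laws

The bound (12) holds, for all disjoint bounded sets $S,T$ of pairs, under each of the three laws
$$\mu_d,\qquad\nu_d^+,\qquad\nu_{d+1}^-\qquad\text{on }\Omega_d.\tag{16}$$

For $\mu_d$, take $X=\emptyset$. Under $\pi_d$ or $\pi_{d+1}$, the layer $M=G^+\setminus G^-$ is uniform, because all layers are equivalent under permutations fixing $w$. So $M$ contains $k$ specified pairs with probability $O(n^{-k})$. Given $M$, Lemma 7 applies to $G^-$ with $X=M$. The factors indexed by pairs in $M$ are constants of absolute value at most 1. Each such pair costs $O(1/n)$ in probability, and $1/n\le p\eta$. This proves the assertion.

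Put $W=B/d$. A *pattern* is a loopless multigraph $H$. When $n$ is odd, one of its vertices may be designated as a root. Define
$$\Gamma_H=\sum_\phi\prod_{ab\in E(H)}W_{\phi(a)\phi(b)},$$
where the sum is over injective maps $\phi:V(H)\to[n]$. For odd $n$, we require that the root, if present, maps to $w$, and that no other vertex does.

A *core* is a nonempty simple pattern with no isolated vertex, in which every non-root vertex has degree at least 2. Every core contains a cycle, so it has at least three edges.

**Lemma 8.** For each fixed core $F$, under each law in (16),
$$\mathbb P\big(|\Gamma_F|>d^{-e(F)/2+1/4}\big)=O(n^{-10}).$$

*Proof.* Put $e=e(F)$, and expand $\mathbb E(d^e\Gamma_F)^k$ for a fixed even $k$. Suppose the union of the $k$ copies of $F$ has $s$ edges covered once and $t$ edges covered more than once. Then $s+2t\le ke$. The union has at most $s+t$ non-root vertices, since each has degree at least 2.

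For $i\ge2$ we have $B_f^i=\alpha+\beta A_f$, with constants $\alpha=O(p)$ and $\beta=O(1)$. By (12), each term has expectation $O(p^{s+t}\eta^s)$. Each overlap type therefore contributes
$$O(n^{s+t}p^{s+t}\eta^s)=O(d^{t+s/2}\log^sn)=O(d^{ke/2}\log^{ke}n).\tag{17}$$
Since $d\ge n^\delta$, Markov's inequality with $k$ large proves the lemma. ∎

### 4.3. Triangles

Let $Z=\sum_{a<b<c}B_{ab}B_{bc}B_{ca}$. On $d$-regular graphs $AJ=dJ$, so $T_3-Z=(\operatorname{tr}A^3-\operatorname{tr}B^3)/6$ is constant. The next lemma therefore proves Theorem 2(a).

**Lemma 9.** In $G(n,d)$, all moments of $Z/\sqrt{\binom n3p^3(1-p)^3}$ converge to those of $\mathcal N(0,1)$.

*Proof.* We first improve (12). Let $S=\{e_1,\dots,e_s\}$ be the edge set of a nonempty vertex-disjoint union of triangles. We claim that
$$\mathbb E\prod_{e\in S}B_e=O(p^s\eta^{s+1}).\tag{18}$$

Use (14), where now $p_0=p$. By (13) and (15), the choices in which some $f_i$ shares a vertex with $S$ or with another $f_j$ contribute $O((p\eta)^s/d)$. Fix any other choice, and let $R$ be the set of vertices involved.

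In the mixed difference of (11), the terms with $|\mathbf l|>s$ contribute $O(p^s\eta^{s+1})$ to the expectation. For $|\mathbf l|=s$, the mixed difference of $\prod_u\binom{\deg_xu}{l_u}$ does not depend on the other pairs in $R$. It equals the coefficient $[\theta^{\mathbf l}]\Pi$, where
$$\Pi(\theta)=\prod_{i\le s}\Big(\sum_{u\in e_i}\theta_u-\sum_{u\in f_i}\theta_u\Big).$$
These terms therefore contribute
$$\sum_{|\mathbf l|=s}[\theta^{\mathbf l}]\Pi\cdot\mathbb E\Big[\mathbf 1_{\mathcal E}\,\Lambda\prod_{u}c_{l_u}(m_u)\Big],\qquad\Lambda=\binom{\binom{|R|}2-2s}{j-s}\Big/\sum_{|x|=j}\Psi(x).\tag{19}$$
The law of $G(n,d)$ is invariant under permutations of $R$. So the expectation in (19) depends only on the multiset of entries of $\mathbf l$.

We show that the coefficients of $\Pi$ sum to zero over each such multiset. Let the $\theta_u$ be bounded independent random variables with a common law. Averaging over the ends of the $f_i$ centres the remaining variables. Each triangle then contributes a factor $\mathbb E(\xi_1+\xi_2)(\xi_2+\xi_3)(\xi_3+\xi_1)$ with independent centred $\xi_i$. This factor is zero, so $\mathbb E\Pi=0$.

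But $\mathbb E\Pi$ is a polynomial in the first $s$ moments of the common law, and its coefficients are the sums in question. The possible moment vectors contain an open set, so all these sums vanish. Thus (19) is zero, which proves (18).

Now expand $\mathbb EZ^k$ as in Lemma 8. If the union has fewer than $s+t$ vertices, or if $s+2t<3k$, the calculation (17) gives $o(d^{3k/2})$. Otherwise the union is 2-regular. It then consists of vertex-disjoint triangles, each used once or twice. On the doubled edges use
$$B_e^2=p(1-p)+(1-2p)B_e.\tag{20}$$
If some triangle is used once, (12) and (18) gain a factor $\eta$, and the contribution is again $o(d^{3k/2})$. If all are used twice, the expectation is $(1+O(\eta))(p(1-p))^{3k/2}$. There are $(1+o(1))(k-1)!!\binom n3^{k/2}$ such terms when $k$ is even, and none when $k$ is odd. ∎

## 5. Large degrees

Let $K$ be a sufficiently large constant depending on $\delta$. Call $G\in\Omega_d$ *good* if $|\Gamma_F|\le d^{-e(F)/2+1/4}$ for all cores $F$ with at most $K$ edges. By Lemma 8, $G$ is good with probability $1-O(n^{-10})$ under each law in (16).

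Put $\widehat\Gamma_H=n^{1-c(H)}\Gamma_H$. In this section, a *constant* may depend on $n$ and $d$, but not on $G$.

**Lemma 10.** Let $H$ be a fixed pattern with $e\le K$ edges. There is a constant $a_H=O(nd^{-e/2})$ such that, for good $G$,
$$\widehat\Gamma_H=a_H+O\big(d^{-\max(e,3)/2+1/4}\big).$$
The error is zero if $e\le2$, or if $n$ is even and $H$ has at most two vertices.

*Proof.* Apply the following identities for as long as possible.

1. *Parallel edges.* By (20), $W_{uv}^2=\frac{1-2p}dW_{uv}+\frac{p(1-p)}{d^2}$. The last coefficient is $O(1/(nd))$, and deleting the two edges creates at most one new component.

2. *A non-root leaf attached to $u$.* Sum over the image of the leaf. The result is the row sum of $W$ at $u$, minus the terms in which the leaf is identified with another vertex or, for odd $n$, sent to $w$. Row sums of $W$ vanish, except possibly at $w$, where the sum is a constant of size $O(1/d)$. None of these terms has more components than before.

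3. *An isolated vertex.* Delete it. This produces a constant factor of at most $n$ and removes one component.

The process terminates, because each rule removes an edge, a non-root vertex or an isolated root, and only rule 2 can introduce a root. In terms of the $\widehat\Gamma$'s, all coefficients are bounded, and each lost edge brings a factor $O(d^{-1/2})$.

We end with the empty pattern, for which $\widehat\Gamma=n$, and with cores $F$, whose coefficients are $O(d^{-(e-e(F))/2})$. Since $|\widehat\Gamma_F|\le|\Gamma_F|$, the estimate follows. In the two stated special cases, no core can arise. ∎

The trace $\operatorname{tr}W^{2k}$ is a sum of boundedly many $\Gamma_H$, with $H$ connected and $e(H)=2k$. So it is $O(nd^{-k})$ for good $G$. Taking $k\ge3/\delta$ gives
$$\|W\|_{\rm op}=O(d^{-1/3}).\tag{21}$$

**Lemma 11.** Let $r=1$ if $n$ is even, and $r\in\{0,2\}$ if $n$ is odd. For good $G\in\Omega_d$, each of $\log Y(G)$ and $\log Y(\overline G)$ is a constant plus $O(d^{-5/4})$.

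*Proof.* Let $G'$ be $G$ or $\overline G$, and let $D\in\{d,n-1-d\}$ be the common degree of its vertices other than $w$. Then $D=\Omega(d)$.

Replace $w$ by $r$ mutually nonadjacent copies of itself. Let $A'$ be the adjacency matrix of the resulting graph, which has $N=n-1+r$ vertices. Then $Y(G')=\operatorname{haf}(A')/r!$.

The row sums of $A'$ lie in $[D-1,D+1]$. Add a nonnegative diagonal to $A'/(D+1)$ to obtain a doubly stochastic matrix $P$. Its entries are $O(1/d)$. Deleting or duplicating a row and column is a perturbation of norm $O(d^{-1/2})$. So (21) gives $\|P-J/N\|_{\rm op}=O(d^{-1/3})$, and Theorem 5 applies with $\gamma=\delta/4$.

We convert each term of (1) into patterns. First expand every edge using
$$(P-J/N)_{uv}=\frac{A'_{uv}}{D+1}-\frac1N+\mathbf 1_{u=v}\Big(1-\sum_x\frac{A'_{ux}}{D+1}\Big).$$
Next, split the sums according to which vertices coincide and which are sent to copies of $w$. Finally, write each off-diagonal adjacency entry of $G'$, divided by $D+1$, as $\alpha/n+\beta W_{uv}$ with bounded constants $\alpha,\beta$.

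In these operations the number of components increases only when an edge is deleted, and each deletion brings a factor $O(1/n)$. So each term of (1) is a combination of boundedly many $\widehat\Gamma_H$, with bounded constant coefficients. Lemma 10 completes the proof. ∎

*Proof of Proposition 4(i) for $d\ge n^{1/30}$.* Take $\delta=1/40$. The good graphs have probability $1-O(n^{-10})$ under both $\mu_d$ and $\nu_d^+$. By Lemma 11, the density $\nu_d^+/\mu_d$ on this set is a constant times $1+O(d^{-5/4})$.

Summing over the good graphs shows that this constant is $1+O(d^{-5/4})$. Hence $d_{TV}(\nu_d^+,\mu_d)=O(d^{-5/4})$. The same argument on $\Omega_{d-1}$, with $Y(\overline G)$, treats $\nu_d^-$. ∎

*Proof of Theorem 2(b).* Apply Theorem 5 to $P=A/d$. The matrix $P-J/n$ has diagonal entries $-1/n$ and off-diagonal entries $W_{uv}+\frac1{n(n-1)}$. Expand (1) into patterns. Every edge that does not become a $W$-edge costs $O(1/n)$, even after accounting for new components.

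By Lemma 10, every term is then a constant plus $O(d^{-7/4})$ on good graphs, except the injective triangle term $b_{C_3}\Gamma_{C_3}=6b_{C_3}Z/d^3$. This term is $O(d^{-5/4})$. So for some constant $y$, and all good graphs,
$$Y=y\big(1+6b_{C_3}Z/d^3+O(d^{-7/4})\big).$$
We have $\mathbb E[Y\mathbf 1_{\rm good}]/\mathbb EY=\nu_d^+(\text{good})=1-O(n^{-10})$. Lemma 9 and the bound $|Z|\le n^3$ give $\mathbb E[Z\mathbf 1_{\rm good}]=o(d^{3/2})$. Hence $y/\mathbb EY=1+o(d^{-3/2})$. On good graphs, therefore,
$$\frac Y{\mathbb EY}-1=-(1+o(1))\frac Z{d^3}+o(d^{-3/2}).$$
Now apply Lemma 9. ∎

## 6. Small degrees

Assume $3\le d\le n^{1/30}$, and put $s=d-1$ and $N=n-1+r$. We use the pairing model [B]: each vertex has as many points as its degree, and all points are paired uniformly. Conditioned on being simple, the resulting graph is uniform.

We need one published estimate.

**McKay's theorem** [M, Theorem 4.6]. Let $g$ be a degree sequence with even sum $m$ and maximum $\Delta\ge1$. Let $X$ be a graph, and suppose that $\widehat\Delta:=\Delta(\Delta+\Delta(X))=o(m)$. The probability that the pairing is simple and shares no edge with $X$ is
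$$\exp\big(-\lambda-\lambda^2-\zeta+O(\widehat\Delta^2/m)\big),\qquad\lambda=\frac{\sum_vg_v(g_v-1)}{2m},\quad\zeta=\frac{\sum_{uv\in X}g_ug_v}m.\tag{22}$$

Take $g=h$ and $X=G^-$. Then $\lambda$ and $\zeta$ depend only on the degree sequences. Hence
$$Y(\overline{G^-})=\text{const}\cdot(1+O(d^2/n)),\qquad d_{TV}(\nu_d^-,\mu_{d-1})=O(d^2/n).\tag{23}$$
This also holds for $d=1,2$.

### 6.1. The second moment

We show that, under $\mu_d$,
$$\frac{\mathbb EY^2}{(\mathbb EY)^2}=\exp\Big(\sum_{k\ge3}\frac1{2ks^k}\Big)+O(d^2n^{-1/5}).\tag{24}$$
The right side is $1+O(d^{-3})$, so $d_{TV}(\nu_d^+,\mu_d)=O(d^{-3/2})$. Together with (23), this completes Proposition 4(i).

For even $n$, estimates of this kind are due to Bollobás and McKay [BM] and Gao [G1]; see also [AH]. We give the calculation because we need odd $n$ and a weighted version.

Consider the pairing model for $\Omega_d$, which has $m=dn+O(1)$ points. A *selection* $\sigma$ consists of $h_v$ points at each vertex $v$. It is *closed* if it is a union of pairs. In a simple pairing, closed selections correspond to layers. We use three laws:

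- $\mathbb P_0$ is the uniform pairing.
- Under $\mathbb P_1$, choose a uniform selection and condition the pairing to make it closed.
- Under $\mathbb P_{2,j}$, for even $j$, choose two uniform selections conditioned on $|\sigma_1\cap\sigma_2|=j$, and condition the pairing to make both closed.

Under the last law, the four membership classes of points are paired independently and uniformly. Counting pairs of selections gives
$$\frac{\mathbb EY^2}{(\mathbb EY)^2}=\frac{\mathbb P_0(\text{simple})}{\mathbb P_1(\text{simple})^2}\sum_{j\text{ even}}a_j\,\mathbb P_{2,j}(\text{simple}),\tag{25}$$
where, for independent uniform selections,
$$a_j=\mathbb P(|\sigma_1\cap\sigma_2|=j)\,\frac{(j-1)!!\,(N-j-1)!!^2\,(m-2N+j-1)!!\,(m-1)!!}{(N-1)!!^2\,(m-N-1)!!^2}.$$
The fraction equals $\operatorname{hyp}(m/2,N/2;j/2)/\operatorname{hyp}(m,N;j)$, where $\operatorname{hyp}(m,N;j)=\binom Nj\binom{m-N}{N-j}/\binom mN$. The overlap $|\sigma_1\cap\sigma_2|$ is a $\operatorname{Bin}(n-1,1/d)$ variable plus an independent variable in $\{0,1,2\}$.

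*The tails.* Put $x=\min(j/n,1)$. Stirling's formula gives $a_j\le n^{O(1)}e^{-nI(x)}$, where
$$2I(x)=x\log(dx)-(d-2+x)\log\frac{d(d-2+x)}{(d-1)^2}.$$
We have $I(1/d)=I'(1/d)=0$ and
$$I''(x)=\frac{d-2}{2x(d-2+x)}\ge\frac14.$$
The prefactor in (25) is $e^{O(d^2)}$ by (22). So the terms outside the window $|j-n/d|\le n^{3/5}$ contribute $e^{-\Omega(n^{1/5})}$.

*The window.* Put $v_1=ns/d^2$ and $v_2=ns^2/d^3$. Let $\varphi_v$ be the centred normal density of variance $v$. Inside the window, Stirling's formula gives
$$a_j=\big(1+O(d^2n^{-1/5})\big)\,\frac{2\varphi_{v_1}\varphi_{2v_2}}{\varphi_{v_2}}(j-n/d).$$
Summing over even $j$ and evaluating the Gaussian integral,
$$\sum_ja_j=\big(1+O(d^2n^{-1/5})\big)\sqrt{\frac s{s-1}}.\tag{26}$$

*Simplicity.* Under $\mathbb P_1$, the selected pairs form a simple graph with probability $1-O(1/n)$. Under $\mathbb P_{2,j}$, with $j$ in the window, they do so with probability $e^{-1/2}+O(1/n)$. This follows from inclusion–exclusion on the common edges of the independent matchings of $\sigma_1\setminus\sigma_2$ and $\sigma_2\setminus\sigma_1$. Loops and multiple edges at $w$ have probability $O(1/n)$.

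Apply (22) to the unselected points, with $X$ the graph of selected pairs. Under $\mathbb P_{2,j}$, a fraction $1/d+O(n^{-2/5})$ of the vertices have $s$ unselected points. The others, apart from $w$, have $s-1$. Up to an error $O(d^2n^{-2/5})$ in the exponent of (22), the parameters are as follows.

| Law | $\lambda$ | $\zeta$ |
|---|---|---|
| $\mathbb P_0$ | $s/2$ | $0$ |
| $\mathbb P_1$ | $(s-1)/2$ | $s/2$ |
| $\mathbb P_{2,j}$ | $(s-1)^2/(2s)$ | $1/2+(s-1)^2/s$ |

Substituting, and including the factor $e^{-1/2}$, gives
$$\frac{\mathbb P_0(\text{simple})\,\mathbb P_{2,j}(\text{simple})}{\mathbb P_1(\text{simple})^2}=\exp\Big(-\frac1{2s}-\frac1{4s^2}+O(d^2n^{-2/5})\Big).$$
Since $\log\sqrt{s/(s-1)}=\sum_{k\ge1}1/(2ks^k)$, this and (26) prove (24).

### 6.2. Fixed degree: proof of Proposition 4(ii)

For fixed $d$, short cycles keep $\nu_d^+$ away from $\mu_d$. This is the phenomenon behind small subgraph conditioning [RW, J2]. We remove their effect by reweighting only the cycles that meet the added layer, which leaves the law of $G^-$ asymptotically unchanged.

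**Cycle counts.** Put $\lambda_k=s^k/(2k)$ and $\delta_k=(-1/s)^k$. For a matching $\tau$ in the labelled cycle $C_k$, put
$$q(\tau)=\frac{(s-1)^{k-2|\tau|}}{s^{k-|\tau|}}.$$
Then
$$\sum_\tau q(\tau)=\operatorname{tr}\begin{pmatrix}1-1/s&1/s\\1&0\end{pmatrix}^k=1+\delta_k.\tag{27}$$

Classify the short cycles by which of their edges lie in each selection. Under $\mathbb P_1$, and uniformly under $\mathbb P_{2,j}$ in the window, the counts converge to independent Poisson variables. Each labelled type contributes
$$\lambda_kq(\tau)\ \text{ under }\mathbb P_1,\qquad\lambda_kq(\tau_1)q(\tau_2)\ \text{ under }\mathbb P_{2,j}\tag{28}$$
to the mean of its isomorphism class.

This is the usual factorial moment calculation [B]. Colour each point by its membership in the selections. All colour classes have linear size. Since $j/n\to1/d$, the frequencies of the colours at the vertices converge to those of independent selections.

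For a specified type, each vertex of the cycle contributes $nds$ times the probability that two given points at a vertex have the required colours. Each edge contributes the reciprocal of the size of its colour class. These probabilities factor over the selections. For one selection with $t=|\tau|$, their ratio is
$$\frac{(1/d)^{2t}\,((d-2)/d)^{k-2t}}{(1/d)^t\,(s/d)^{k-t}}=q(\tau).$$
Dividing by $2k$ gives (28).

The same calculation factors over vertex-disjoint cycles. Unions of distinct overlapping cycles have more edges than vertices and contribute $O(1/n)$. So do cycles through $w$. The Poisson limit includes loops and double edges, so conditioning on simplicity does not change it for $k\ge3$.

**The weights.** For $k\ge3$ put
$$\omega_k=\frac{s^k-(s-1)^k}{s^k+(-1)^k-(s-1)^k}>0.$$
Give weight $\omega(\emptyset)=1$ to the empty matching of $C_k$, and weight $\omega(\tau)=\omega_k$ to all others. By (27),
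$$\sum_\tau q(\tau)\omega(\tau)=1.\tag{29}$$

Fix integers $K$ and $T$. For a nested pair, let $X_k$ be the number of $k$-cycles of $G^+$ that are not contained in $G^-$. Define the bounded weight
$$f=\mathbf 1\{G^+\text{ has at most }T\text{ cycles of length}\le K\}\prod_{k=3}^K\omega_k^{X_k}.$$
Let $\pi'$ be the law proportional to $f\pi_d$. We take limits first as $n\to\infty$, and then as $T\to\infty$.

**The upper marginal.** Its density with respect to $\mu_d$ is $Y_f/\mathbb EY_f$, where $Y_f(G^+)$ is the sum of $f$ over the layers of $G^+$.

To obtain $\mathbb EY_f^2/(\mathbb EY_f)^2$, multiply the $j$th term of (25) by
$$\mathbb E_{2,j}[f_1f_2\mid\text{simple}]\big/\mathbb E_1[f\mid\text{simple}]^2,$$
where $f_i$ is the weight associated with $\sigma_i$. By (27)–(29), the two expectations tend respectively to
$$\exp\Big(\sum_{k=3}^K\lambda_k\big(1-(1+\delta_k)^2\big)\Big)\qquad\text{and}\qquad\exp\Big(-\sum_{k=3}^K\lambda_k\delta_k\Big).$$
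Terms outside the window remain negligible, because $f$ is bounded. Since $\lambda_k\delta_k^2=1/(2ks^k)$, (24) yields
$$\lim_{T\to\infty}\lim_{n\to\infty}\frac{\mathbb EY_f^2}{(\mathbb EY_f)^2}=\exp\Big(\sum_{k>K}\frac1{2ks^k}\Big).\tag{30}$$

**The lower marginal.** By (23), its density with respect to $\mu_{d-1}$ is proportional to $(1+o(1))\,\mathbb E_{\pi_d}[f\mid G^-]$.

Under $\mu_{d-1}$, the number of cycles of length at most $2K$ is bounded in probability [B]. Fix a graph $G^-$ with $O(1)$ such cycles. By (22), the added layer contains $t$ specified disjoint non-edges avoiding $w$ with probability $(1+o(1))n^{-t}$. It contains any $t$ specified pairs with probability $O(n^{-t})$.

For $1\le i<K$, the graph $G^-$ has $(1+o(1))ns(s-1)^{i-1}$ oriented paths with $i$ edges. A cycle of type $\tau\ne\emptyset$ consists of $|\tau|$ such paths joined by layer edges. Hence its type contributes $\lambda_kq(\tau)+o(1)$ to the conditional mean of $X_k$.

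The factorial moments again factor over vertex-disjoint cycles. To bound the overlapping ones, delete the layer edges from their union. Each remaining component can be placed in $O(n)$ ways and contains at least two ends of layer edges. So the contribution is $O(1/n)$ unless every component contains exactly two. In that case, distinct overlapping cycles use the same layer edges. They then force a cycle of $G^-$ of length at most $2K$, which leaves only $O(1)$ placements for its component. Likewise, a component containing $w$ has only $O(1)$ placements.

Thus, given $G^-$, the variables $X_3,\dots,X_K$ converge to independent Poisson variables whose means do not depend on $G^-$. Let $t_0$ be the number of cycles of $G^-$ of length at most $K$. It follows that
$$\mathbb E_{\pi_d}[f\mid G^-]-\psi(T-t_0)\to0\quad\text{in probability},$$
for a deterministic function $\psi$ that increases to a finite positive limit. Since $t_0$ is bounded in probability and $f$ is bounded, the distance of the lower marginal from $\mu_{d-1}$ tends to zero in our order of limits.

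Combining this with (30) and the Cauchy–Schwarz inequality,
$$\limsup_{n\to\infty}\rho(n,d)\le\Big[\exp\Big(\sum_{k>K}\frac1{2ks^k}\Big)-1\Big]^{1/2}.$$
Letting $K\to\infty$ proves Proposition 4(ii), and completes the proof of Theorem 1. ∎

*Proof of Corollary 3.* The conditioned union has law proportional to $Y(G)$ on $\Omega_d$. For $d\le2n/3$, apply Proposition 4(i). For larger $d$, the complement of the union has law $\nu_{n-d}^-$. Apply (23) if $n-d\le n^{1/30}$, and Proposition 4(i) otherwise. ∎
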